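\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cat}{{\rm CAT}(0)}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\Xt}{\widetilde{X}}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{rem}{Remark}
\newtheorem{cor}{Corollary}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}

\title{Cubical complexes and K\"ahler groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We describe all actions of K\"ahler groups on finite dimensional $\cat$ cubical complexes, with no local finiteness assumption and no assumption at infinity. It follows that a cocompact lattice in ${\rm PU}(n,1)$, $n\ge 2$, has no proper action on such a complex, and that a K\"ahler group has a fixed point on all of them exactly when its virtual first Betti number is zero. The proof goes through a structure theorem for two-ended coverings of compact K\"ahler manifolds.
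\end{abstract}


\section{Introduction}

Fundamental groups of compact K\"ahler manifolds are called {\it K\"ahler groups}; see~\cite{abckt} for background. Py~\cite{py} proved that a homomorphism from such a group to a Coxeter group virtually factors through a product of surface groups and an Abelian group, and he raised the problem of understanding actions on general $\cat$ cubical complexes. In this note we solve that problem for all complexes of finite dimension.

Let us fix some terminology. Manifolds are connected, and groups act on cubical complexes by cubical automorphisms. A {\it surface group} is the fundamental group of a closed Riemann surface of genus at least $2$. A {\it fibration} is a proper surjective holomorphic map onto a Riemann surface, with connected fibers. If $X$ is a compact K\"ahler manifold, we call a homomorphism defined on $\pi_1(X)$ {\it standard} if it is
\begin{itemize}
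\item either a surjection $\pi_1(X)\to\Z$,
\item or the surjection $\pi_1(X)\to\pi_1(\Sigma)$ induced by a fibration of $X$ onto a closed Riemann surface $\Sigma$ of genus at least $1$.
\end{itemize}
Irreducible complexes and essential actions are defined in Section~\ref{background}. Our main result is the following.

\begin{main}\label{A}
Let $X$ be a compact K\"ahler manifold whose fundamental group $\Gamma$ acts on a $\cat$ cubical complex $C$ of finite dimension $d$. Then there are a finite cover $X_0\to X$, an integer $0\le k\le d$ and standard homomorphisms $p_1,\ldots,p_k$ of $\Gamma_0=\pi_1(X_0)$ such that the group
$$\{g\in\Gamma_0 : p_1(g),\ldots,p_k(g)\ \hbox{are all trivial}\}$$
fixes a point of $C$. If $C$ is irreducible and the action is essential, one can take $k\le 1$.
\end{main}

The bound $k\le d$ is sharp: take a simple complex torus of large dimension, and let its fundamental group act on $\R^d$ through a surjection onto $\Z^d$.

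Actions on trees were described by Gromov and Schoen~\cite{gs}. Delzant and Gromov~\cite{dg} treated hyperbolic K\"ahler groups with quasiconvex codimension one subgroups. The closest earlier result is due to Delzant and Py~\cite[Theorem A]{dp}. They obtain the conclusion of Theorem~\ref{A}, with a single fibration over a hyperbolic surface, when $C$ is irreducible and {\it locally finite}, and the action is essential, has no invariant flat and has {\it no fixed point in the visual boundary}. From this they classify the K\"ahler groups acting properly and cocompactly on such complexes. For complexes which are not locally finite, Bregman, Groves and Zhu~\cite{bgz} handled relatively geometric actions of groups which are hyperbolic relative to residually finite subgroups. Theorem~\ref{A} needs none of these hypotheses.

\begin{cor}\label{hom}
Let $G$ be a group acting with finite vertex stabilizers on a finite dimensional $\cat$ cubical complex. Let $X$ be a compact K\"ahler manifold and $\varphi:\pi_1(X)\to G$ a homomorphism. There are a finite cover $X_0\to X$, with fundamental group $\Gamma_0$, and fibrations $X_0\to\Sigma_i$ onto closed Riemann surfaces of genus at least $2$, such that the kernel of
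$$\Gamma_0\to(\Gamma_0)_{\rm ab}\times\pi_1(\Sigma_1)\times\cdots\times\pi_1(\Sigma_m)$$
has finite image under $\varphi$. If $G$ is virtually torsion-free, this image can be made trivial.
\end{cor}

Coxeter groups are virtually torsion-free and admit such actions, by a theorem of Niblo and Reeves~\cite{nibloreeves}. So Corollary~\ref{hom} contains the main theorem of~\cite{py}. The obstruction found there for complex hyperbolic lattices also extends.

\begin{cor}\label{hyp}
Let $\Gamma$ be an infinite Gromov hyperbolic group which is virtually K\"ahler and is not virtually a surface group, for instance a cocompact lattice in ${\rm PU}(n,1)$ with $n\ge2$. For every action of $\Gamma$ on a finite dimensional $\cat$ cubical complex, some infinite normal subgroup of $\Gamma$ fixes a point. In particular, no such action is proper.
\end{cor}

Since nothing is assumed about the action in Theorem~\ref{A}, it also yields a fixed point criterion.

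\begin{cor}\label{fix}
A K\"ahler group fixes a point whenever it acts on a finite dimensional $\cat$ cubical complex if and only if all its finite index subgroups have finite abelianization.
\end{cor}

Behind Theorem~\ref{A} is a result on ends of covering spaces. Napier and Ramachandran~\cite{nr1,nr2} proved that a covering of a compact K\"ahler manifold with at least three ends admits a fibration. With two ends this fails, as one sees from infinite cyclic coverings of complex tori. We show that, apart from one very constrained situation, infinite cyclic coverings account for all failures.

\begin{main}\label{B}
Let $X$ be a compact K\"ahler manifold, and let $H$ be a subgroup of $\Gamma=\pi_1(X)$ such that the corresponding covering of $X$ has at least two ends. Then one of the following holds.
\begin{enumerate}
\item There are a finite cover $X_0\to X$ and a fibration $X_0\to\Sigma$ onto a closed Riemann surface of genus at least $1$, such that $H$ contains the kernel of $\pi_1(X_0)\to\pi_1(\Sigma)$.
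\item There are a finite index subgroup $\Gamma_0\subset\Gamma$ and a surjection $\Gamma_0\to\Z$ with kernel $H\cap\Gamma_0$.
\item The group $H$ is finitely generated and surjects onto $\Z^2$, and the set of double cosets $H\backslash\Gamma/H$ is finite.
\end{enumerate}
\end{main}

We know no example of the third case, but we have not been able to exclude it. It is the only obstacle to removing the assumption on the dimension from Theorem~\ref{A}:

\begin{main}\label{C}
Let $X$ be a compact K\"ahler manifold whose fundamental group $\Gamma$ acts on an arbitrary $\cat$ cubical complex $C$. Then either the first conclusion of Theorem~\ref{A} holds with some finite $k$, or $C$ has a half-space $\h$ with the following properties: the orbit of $\h$ is infinite, $\h$ crosses all but finitely many of its translates, and the stabilizer of $\h$ is as in the third case of Theorem~\ref{B}.
\end{main}

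As in~\cite{dg,dp}, we attach to a half-space a pluriharmonic function on the covering defined by its stabilizer, and we study the associated holomorphic foliation. The use of such functions, and the observation that leaves of finite volume are compact, go back to Gromov, Li, and Napier and Ramachandran~\cite{gromov89,gromov91,li,nr1}. Our proof adds two steps. The first is that half-spaces which do not cross define the same foliation (Proposition~\ref{cross}). This is a variant of Gromov's cup product lemma~\cite{gromov91}, carried out on a covering where neither of the two differentials need be square integrable. The second is that, when the leaves are not compact, the holonomy forces any two of our functions with the same foliation to be affinely related (Lemma~\ref{affine}).

Section~\ref{background} collects what we need about cubical complexes and fibrations. The theorems and their corollaries are proved in Section~\ref{proofs}.


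\section{Cubical complexes and fibered coverings}\label{background}

Let $C$ be a $\cat$ cubical complex; see~\cite{cs,sageev} for the basic theory. We view half-spaces as sets of vertices, and write $\h^*$ for the complement of $\h$. A half-space {\it separates} two vertices if it contains exactly one of them. Two half-spaces $\h,\kk$ (or their hyperplanes) {\it cross} if the four sets $\h\cap\kk$, $\h\cap\kk^*$, $\h^*\cap\kk$, $\h^*\cap\kk^*$ are nonempty. We use the following facts.
\begin{itemize}
\item The number of half-spaces separating two vertices is twice their combinatorial distance. If $m$ half-spaces cross pairwise, then $\dim C\ge m$~\cite{sageev}.
\item A group which has a bounded orbit of vertices fixes a point of $C$. In arbitrary dimension this is due to Gerasimov~\cite{gerasimov}; see also~\cite{cornulier}.
\item Suppose that $\dim C<\infty$ and that the hyperplanes are divided into two nonempty families, each member of the first crossing each member of the second. Then $C$ is a nontrivial product~\cite[Lemma 2.5]{cs}.
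\end{itemize}
The complex is {\it irreducible} if it is not a nontrivial product. An action is {\it essential} if no orbit lies in a bounded neighborhood of a half-space.

Let a finitely generated group $\Gamma$ act on $C$, and fix a vertex $o$. We call a half-space {\it deep} if infinitely many of its translates contain $o$ and infinitely many do not.

\begin{lemma}\label{deep}
\begin{enumerate}
\item The deep half-spaces form finitely many orbits. The number of non-deep half-spaces separating $o$ from $go$ is bounded independently of $g\in\Gamma$.
\item Let $N\subset\Gamma$ be a finitely generated subgroup. Only finitely many half-spaces have a finite $N$-orbit and separate two points of $No$.
\item If the action is essential, every half-space is deep.
\end{enumerate}
\end{lemma}
{\it Proof.} If a half-space separates two points of $No$, one of its $N$-translates separates $o$ from $\nu o$, for some $\nu$ in a fixed finite generating set of $N$. Such half-spaces therefore form finitely many $N$-orbits. This proves the second point and, for $N=\Gamma$, the first sentence of the first point. In a non-deep orbit, either the members containing $o$ or the members missing $o$ are finite in number, say $m$. Then at most $2m$ members separate $o$ from $go$, which completes the first point.

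Finally, suppose that only finitely many translates of $\h$ contain $o$. Then $\Gamma o\cap\h$ is a finite union of orbits of the stabilizer of $\h$, so $\Gamma o$ lies in a bounded neighborhood of $\h^*$. The same argument applies with $\h$ and $\h^*$ exchanged.\hfill $\Box$

\medskip

From now on $(X,\omega)$ is a compact K\"ahler manifold of complex dimension $n$, with universal cover $\Xt$ and fundamental group $\Gamma$. Our theorems are immediate when $n\le1$, so we assume $n\ge2$. We rescale $\omega$ so that the injectivity radius is larger than $2$. For $H\subset\Gamma$ we write $X_H=H\backslash\Xt$. We say that $X_H$ is {\it fibered} if it admits a proper holomorphic map onto a Riemann surface.

The next statement gathers Theorem~0.1, Theorem~0.4 and Lemma~2.5 of~\cite{nr2} (in the numbering of the arXiv version), for coverings of compact manifolds.

\begin{theorem}[Napier--Ramachandran]\label{NR}
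The manifold $X_H$ is fibered in each of the following cases:
\begin{enumerate}
\item it has at least three ends;
\item it has at least two ends and $H$ is not finitely generated;
\item some nonempty open subset of $X_H$ admits a proper holomorphic map onto a Riemann surface.
\end{enumerate}
\end{theorem}

We will use Lelong's lower bound on the volume of analytic sets in the following form.

\begin{lemma}\label{lelong}
Let $F$ be an injectively immersed complex hypersurface of $X_H$, of finite volume $V$. Assume that for every ball $B$ of radius $1$, each component of $F\cap B$ (for the manifold topology of $F$) is a closed submanifold of $B$. Then $F$ is compact. Moreover, it is covered by at most $cV$ connected open subsets, each contained in a ball of radius $1$, where $c$ depends only on $X$.
\end{lemma}
{\it Proof.} Take a maximal $\frac12$-separated set $\{y_i\}$ in $X_H$. The balls $B(y_i,\frac12)$ cover $X_H$, and the balls $B(y_i,1)$ have bounded overlap. By Lelong's inequality, the components of $F\cap B(y_i,1)$ which meet $B(y_i,\frac12)$ have volume bounded below by a positive constant. So there are at most $cV$ of them altogether. Their intersections with the closed balls of radius $\frac12$ are compact and cover $F$.\hfill $\Box$

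\medskip

That a fibration of a covering comes from a finite cover is well known; see~\cite{dg,nr2} and~\cite[Proposition 11]{dp}. We include a proof of the precise form that we need. A {\it general} fiber is one lying over a point outside a suitable discrete set.

\begin{prop}\label{virtual}
Assume that $H$ has infinite index and that $X_H$ is fibered. Then there are a finite index subgroup $\Gamma_1\subset\Gamma$ and a fibration $X_{\Gamma_1}\to\Sigma$, with $\Sigma$ closed of genus at least $1$, with the following property. The kernel $N$ of $\Gamma_1\to\pi_1(\Sigma)$ is contained in $H$, and is the image of the fundamental group of a general fiber. In particular, $N$ is finitely generated.
\end{prop}
{\it Proof.} By Stein factorization we have a fibration $q:X_H\to S$, with $S$ noncompact. Give $S$ the orbifold structure defined by the multiple fibers. Its orbifold universal cover $\widetilde S$ is the disc or the plane. It is classical (see for instance~\cite{catanese}) that the kernel $N$ of $H\to\pi_1^{orb}(S)$ is the image of the fundamental group of any general fiber, and that $q$ lifts to a fibration $X_N\to\widetilde S$.

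We claim that $N$ has finitely many conjugates in $\Gamma$. The general fibers are homologous, hence have the same volume. By Lemma~\ref{lelong}, each is covered by at most $m$ connected open sets contained in unit balls, for a fixed $m$. Let $x\in\Xt$ lie above a general fiber, and let $\widetilde F$ be the component through $x$ of the preimage of that fiber. Choose one lift to $\widetilde F$ of each open set, in such a way that the union $U$ of the lifts is connected and contains $x$. The $N$-translates of $U$ cover the connected set $\widetilde F$. Hence $N$ is generated by the elements $\nu$ with $\nu U\cap U\neq\emptyset$, and these move $x$ by at most $4m$. Such points $x$ are dense. So, fixing $x_0\in\Xt$, every conjugate of $N$ is generated by elements which move $x_0$ by at most $4m+2$. The claim follows.

The normalizer $M$ of $N$ thus has finite index, and $M/N$ acts properly and cocompactly on $X_N$. It permutes the fibers of $X_N\to\widetilde S$, which are the maximal connected compact analytic subsets. So it acts properly and cocompactly on $\widetilde S$, with finite kernel $E$. A finite index subgroup of $M/N$ is then an extension by $E$ of the fundamental group of a closed orientable surface of genus at least $1$, the latter acting freely on $\widetilde S$.

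Any such extension has a finite index subgroup meeting $E$ trivially. Indeed, after passing to the centralizer of $E$ the extension is central, and its class vanishes on a cover of the surface of degree $|E|$. We obtain a finite index subgroup $\Gamma_1/N$ acting freely on $\widetilde S$, and we take for $\Sigma$ the quotient.\hfill $\Box$


\section{Proofs}\label{proofs}

We identify $H$-invariant functions and forms on $\Xt$ with functions and forms on $X_H$. We write $d^c=i(\bar\partial-\partial)$. The letter $c$ denotes positive constants which may change from line to line. We will use the interior estimate
\begin{equation}\label{interior}
|dv(y)|^2\le c\,r^{-2n}\int_{B(y,r)}|dv|^2,
\end{equation}
valid for $r\le1$ and for any harmonic function $v$ on a ball $B(y,r)$ of a covering of $X$.

A {\it cut} is a pair $(H,\phi)$, where $H\subset\Gamma$ and $\phi:X_H\to[0,1]$ is a smooth function such that the set $\{0<\phi<1\}$ is relatively compact, while $\{\phi=0\}$ and $\{\phi=1\}$ are not. A subgroup $H$ belongs to a cut if and only if $X_H$ has at least two ends.

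We start by attaching a pluriharmonic function to a cut. The construction is close to those of~\cite{li,nr1}. We give it in full because the last property below is needed for all types of ends, parabolic or not.

\begin{prop}\label{potential}
Let $(H,\phi)$ be a cut. There is a nonconstant pluriharmonic function $u:X_H\to\R$ with the following properties.
\begin{enumerate}
\item[(a)] The function $|du|$ is bounded.
\item[(b)] For all $a<b$, one has $\int_{\{a\le u\le b\}}|du|^2\le b-a$.
\item[(c)] The function $u$ is bounded below on $\{\phi=1\}$ and bounded above on $\{\phi=0\}$.
\item[(d)] Let $\chi$ be a smooth function of integral $1$, with compact support in the open interval $u(X_H)$. Let $T$ be a $(2n-2)$-form on $X_H$ with bounded measurable coefficients, which is closed as a current. Then
$$\int_{X_H}\chi(u)\,du\wedge d^cu\wedge T=\int_{X_H}d\phi\wedge d^cu\wedge T.$$
\end{enumerate}
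\end{prop}
{\it Proof.} Let $K$ be a compact set containing $\{0<\phi<1\}$, and fix $y_0\in K$. Exhaust $X_H$ by relatively compact, connected, smoothly bounded domains $\Omega_j\supset K$. Let $w_j$ be the continuous function which is harmonic in $\Omega_j$ and equal to $\phi$ outside. It is Lipschitz, has image $[0,1]$, and has finite positive energy $e_j=\int|dw_j|^2$.

One has $\int\langle d\xi,dw_j\rangle=0$ for every Lipschitz function $\xi$ vanishing outside $\Omega_j$. Apply this to $\xi=\phi-w_j$, and to $\xi=\Psi(w_j)-\Psi(1)w_j$ with $\Psi$ smooth and $\Psi(0)=0$. We get $\int\langle d\phi,dw_j\rangle=e_j$ and $\int\Psi'(w_j)|dw_j|^2=e_j\Psi(1)$. So the function $v_j=(w_j-w_j(y_0))/e_j$ satisfies
\begin{equation}\label{flux}
\int\langle d\phi,dv_j\rangle=1\qquad\hbox{and}\qquad\int\psi(v_j)|dv_j|^2\le\int_\R\psi
\end{equation}
for every continuous function $\psi\ge0$. In particular, the energy of $v_j$ on a set is at most its oscillation on that set.

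Suppose that the closed ball of radius $1$ around $y$ lies in $\Omega_j$. Put $\delta=1-d(y,\cdot)$, and let $z$ maximize $\delta^{2n-1}|dv_j|$ on this ball. We may assume that the maximum is positive. Put $r=\delta(z)/2$. On $B(z,r)$ we have $|dv_j|\le2^{2n-1}|dv_j(z)|$, so the oscillation of $v_j$ there is at most $cr|dv_j(z)|$. By~\eqref{interior},
$$|dv_j(z)|^2\le c\,r^{1-2n}|dv_j(z)|.$$
Hence $|dv_j(y)|\le\delta(z)^{2n-1}|dv_j(z)|\le c$, with $c$ independent of $y$ and $j$.

After extraction, the $v_j$ converge smoothly on compact sets to a harmonic function $u$ satisfying (a). By~\eqref{flux} and Fatou's lemma, $u$ is nonconstant and satisfies (b). By the maximum principle, $v_j\ge\min_Kv_j$ on $\{\phi=1\}$ and $v_j\le\max_Kv_j$ on $\{\phi=0\}$. This gives (c).

To see that $u$ is pluriharmonic we use Li's argument~\cite{li}. The form $dd^cu$ is primitive, so $dd^cu\wedge dd^cu\wedge\omega^{n-2}$ is a negative constant times $|dd^cu|^2\omega^n$. Let $\zeta$ be a $\frac1R$-Lipschitz function equal to $1$ on $B(y_0,R)$ and to $0$ outside $B(y_0,2R)$. Stokes' formula for $\zeta^2d^cu\wedge dd^cu\wedge\omega^{n-2}$ and the Cauchy--Schwarz inequality give
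$$\int\zeta^2|dd^cu|^2\le c\int|d\zeta|^2|du|^2\le\frac cR,$$
where the last step uses (a) and (b). Letting $R\to\infty$, we get $dd^cu=0$.

It remains to prove (d). Let $\Psi(t)=\int_{-\infty}^t\chi$ and $\xi=\Psi(u)-\phi$. We must show that $\int d\xi\wedge d^cu\wedge T=0$. By (c), $u$ is bounded on the set $\{\xi\neq0\}$. Choose a smooth compactly supported function $\kappa$ on $\R$ such that $\kappa(u)=1$ on this set, and put
$$\xi_j=\kappa(u)\,\big(\Psi(v_j)-\phi\big).$$
For large $j$, the support of $\chi$ lies in the interior of the image of $v_j$. Then $\xi_j$ is smooth with compact support in $\Omega_j$, so that
$$\int d\xi_j\wedge d^cu\wedge T=\int d(\xi_j\,d^cu)\wedge T=0.$$
The functions $\xi_j$ converge to $\xi$ smoothly on compact sets. The forms $d\xi_j$ are bounded in $L^2$, by (b) and~\eqref{flux}. So they converge weakly in $L^2$ to $d\xi$. They all vanish outside the set $\{u\in{\rm supp}\,\kappa\}$, on which $d^cu\wedge T$ is square integrable by (b). We can therefore pass to the limit.\hfill $\Box$

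\medskip

We call $u$ a {\it potential} of $(H,\phi)$, and $(H,\phi,u)$ a {\it marked cut}. The group $\Gamma$ acts on marked cuts by
$$g\cdot(H,\phi,u)=(gHg^{-1},\phi\circ g^{-1},u\circ g^{-1}).$$
If $\sigma$ is an $H$-invariant function or form on $\Xt$ and $s=gH\in\Gamma/H$, we write $\sigma_s=(g^{-1})^*\sigma$.

\begin{lemma}\label{sum}
Let $(H,\phi,u)$ be a marked cut and $J\subset\R$ a bounded interval. Then
$$\sup_{x\in\Xt}\ \sum_{s\in\Gamma/H,\ u_s(x)\in J}|du_s(x)|^2<\infty.$$
\end{lemma}
{\it Proof.} The sum is that of $|du(y)|^2$ over the points $y$ of one fiber of $X_H\to X$ with $u(y)\in J$. The unit balls around these points are disjoint. By (a), $u$ maps them into a bounded interval depending only on $J$. Now apply~\eqref{interior} and (b).\hfill $\Box$

\medskip

Two marked cuts with potentials $u_1$ and $u_2$ are {\it parallel} if $\partial u_1\wedge\partial u_2=0$ on $\Xt$. The forms $\partial u_i$ are holomorphic and nonzero, so this is a $\Gamma$-invariant equivalence relation. It says that they define the same foliation. The key fact is the following.

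\begin{prop}\label{cross}
If the marked cuts $(H_1,\phi_1,u_1)$ and $(H_2,\phi_2,u_2)$ are not parallel, the map $(\phi_1,\phi_2):\Xt\to[0,1]^2$ has dense image.
\end{prop}
{\it Proof.} Suppose that the image misses $J_1\times J_2$, where the $J_i$ are nonempty open intervals in $(0,1)$. Choose smooth functions $\kappa_i$ with $\kappa_i(0)=0$, $\kappa_i(1)=1$ and with $\kappa_i'$ supported in $J_i$. Put $\psi_i=\kappa_i(\phi_i)$. Then $\psi_i-\phi_i$ has compact support in $X_{H_i}$, so (d) remains true with $\psi_i$ in place of $\phi_i$. Moreover, at each point of $\Xt$, one of $d\psi_1$ and $d\psi_2$ vanishes.

Let $\chi_i\ge0$ be any function as in (d) for $u_i$, and consider the closed $H_i$-invariant forms
$$\theta_i=\chi_i(u_i)\,du_i\wedge d^cu_i,\qquad\eta_i=d\psi_i\wedge d^cu_i.$$
Call an $H_i$-invariant $2$-form $\sigma$ {\it summable} if $\sum_{s\in\Gamma/H_i}|\sigma_s|$ is bounded on $\Xt$. The form $\theta_i$ is summable by Lemma~\ref{sum}. The form $\eta_i$ is summable because it has compact support in $X_{H_i}$.

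Let $M=H_1\cap H_2$. For summable forms $\sigma$ and $\tau$, invariant under $H_1$ and $H_2$ respectively, define
$$I(\sigma,\tau)=\int_{X_M}\sigma\wedge\tau\wedge\omega^{n-2}.$$
Since $\Gamma/M$ injects into $\Gamma/H_1\times\Gamma/H_2$, we have
$$\int_{X_M}|\sigma||\tau|\le\int_X\Big(\sum_{s\in\Gamma/H_1}|\sigma_s|\Big)\Big(\sum_{t\in\Gamma/H_2}|\tau_t|\Big)<\infty.$$
So the integral converges absolutely, and we may sum along the fibers of $X_M\to X_{H_1}$. This gives
$$I(\sigma,\tau)=\int_{X_{H_1}}\sigma\wedge T,\qquad T=\sum_{t\in H_1H_2/H_2}\tau_t\wedge\omega^{n-2}.$$
The form $T$ has bounded coefficients. If $\tau$ is closed, then $T$ is closed as a current, by dominated convergence. Property (d) thus gives $I(\theta_1,\theta_2)=I(\eta_1,\theta_2)$. Exchanging the roles of the two cuts, we get in the same way $I(\eta_1,\theta_2)=I(\eta_1,\eta_2)$. The last integrand is identically zero, so $I(\theta_1,\theta_2)=0$.

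On the other hand,
$$\theta_1\wedge\theta_2\wedge\omega^{n-2}=c\,\chi_1(u_1)\,\chi_2(u_2)\,|\partial u_1\wedge\partial u_2|^2\,\omega^n$$
with $c>0$. Given $x\in\Xt$, we can choose $\chi_i$ positive at $u_i(x)$. Hence $\partial u_1\wedge\partial u_2$ vanishes everywhere.\hfill $\Box$

\medskip

We now study a single marked cut $(H,\phi,u)$. Let
$$L=\{g\in\Gamma:\ \partial u\wedge\partial(u\circ g)=0\}$$
be the stabilizer of its parallelism class. It contains $H$.

\begin{prop}\label{dichotomy}
One of the following holds.
\begin{enumerate}
\item[(I)] There are a subgroup $\Gamma_1\subset L$, of finite index in $\Gamma$, and a standard homomorphism $p$ of $\Gamma_1$ whose kernel $N$ is finitely generated, is contained in $H$, and leaves invariant the potential of every marked cut parallel to $(H,\phi,u)$. If $p$ has target $\Z$, then $N=H\cap\Gamma_1$.
\item[(II)] The group $H$ has finite index in $L$, is finitely generated, and surjects onto $\Z^2$.
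\end{enumerate}
\end{prop}
{\it Proof.} Assume first that $X_H$ is fibered, and take $\Gamma_1$, $\Sigma$ and $N$ from Proposition~\ref{virtual}. The function $u$ descends to $X_N$, where it is constant on the compact connected fibers of $X_N\to\widetilde\Sigma$. So the foliation defined by $\partial u$ is given by the fibers of $\Xt\to\widetilde\Sigma$, and $\Gamma_1\subset L$. The general fibers of $\Xt\to\widetilde\Sigma$ are connected and $N$-invariant, and any potential parallel to $u$ is constant on them. Such a potential is therefore $N$-invariant, and (I) holds.

For the rest of the proof we assume that $X_H$ is not fibered. By Theorem~\ref{NR}, it has exactly two ends and $H$ is finitely generated. Let $Z\subset X_H$ be the zero set of $\partial u$. By a {\it leaf} we mean a leaf of the foliation defined by $\partial u$ on $X_H-Z$, or of its lift to $\Xt$. Fix a holomorphic function $f$ on $\Xt$ with $df=2\partial u$. The function ${\rm Re}\,f-u$ is constant, and
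$$f\circ h=f+i\beta(h)\qquad(h\in H)$$
for some homomorphism $\beta:H\to\R$.

\begin{lemma}\label{recurrence}
Every holomorphic disc $D\subset X_H-Z$ transverse to the leaves contains two distinct points on the same leaf.
\end{lemma}
{\it Proof of the lemma.} Assume the contrary. Shrinking $D$, we may suppose that a branch of $f$ is a bounded coordinate on it. Let $U$ be the union of the leaves meeting $D$; it is open. Extend the coordinate to a function $F:U\to\C$ which is constant on the leaves. Holonomy preserves the analytic continuations of $f$. So $F$ is holomorphic, $dF=2\partial u$, and the fibers of $F$ are single leaves.

The function $u$ is bounded on $U$. The coarea formula and (b) give
$$\int_{F(D)}{\rm vol}\big(F^{-1}(z)\big)\,dA(z)=\int_U|du|^2<\infty.$$
The set $u(Z)$ is countable, because $u$ is constant on each irreducible component of $Z$. So there is a leaf $\Lambda\subset U$ of finite volume contained in a level set of $u$ which avoids $Z$. In a unit ball, the components of $\Lambda$ are then components of smooth fibers of a branch of $f$. By Lemma~\ref{lelong}, $\Lambda$ is compact. Hence $F$ maps some neighborhood of $\Lambda$ properly onto a disc. By Theorem~\ref{NR}, $X_H$ is fibered, a contradiction.\hfill $\Box$

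\begin{lemma}\label{affine}
The group $\beta(H)$ is not discrete. If $(H',\phi',u')$ is a marked cut parallel to $(H,\phi,u)$, then $u'=au+b$ for some real constants $a$ and $b$.
\end{lemma}
{\it Proof of the lemma.} Choose $x_0\in\Xt$ where $du$ and $du'$ are nonzero, and normalize $f$ by $f(x_0)=0$. Take a small round disc $\Delta\subset\C$ centered at $0$ and a holomorphic map $\iota:\Delta\to\Xt$ with $\iota(0)=x_0$ and $f(\iota(z))=z$.

Apply Lemma~\ref{recurrence} to smaller and smaller subdiscs. We obtain points $z_j\neq z_j'$ tending to $0$ and elements $h_j\in H$ such that $\iota(z_j)$ and $h_j\iota(z_j')$ lie on the same leaf of $\Xt$. Comparing the values of $f$ gives $z_j=z_j'+ib_j$, where $b_j=\beta(h_j)$. The numbers $b_j$ are nonzero and tend to $0$. This proves the first assertion (one may always take $u'=u$).

By holonomy, $\iota(z+ib_j)$ and $h_j\iota(z)$ lie on the same leaf for all $z$ near $z_j'$. The function $u'$ is constant on the leaves. So the harmonic functions $G=u'\circ\iota$ and $G_j=u'\circ h_j\circ\iota$ satisfy
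$$G_j(z)=G(z+ib_j)$$
near $z_j'$, and then on the whole convex set $\Delta\cap(\Delta-ib_j)$ by analytic continuation. It follows that $G_j(0)\to G(0)$ and $dG_j(0)\to dG(0)$. The latter is nonzero, since $du'(x_0)$ is nonzero and vanishes along the leaf.

Thus the translates $u'\circ h_j$ have bounded values at $x_0$, and for large $j$ their differentials at $x_0$ stay away from zero. By Lemma~\ref{sum} applied to $u'$, there are only finitely many distinct functions among them. After extraction, $G_j$ does not depend on $j$, and so it equals its limit $G$. Hence $G(z+ib_j)=G(z)$ for a sequence of nonzero $b_j$ tending to $0$.

Therefore $G$ depends only on ${\rm Re}\,z$. Being harmonic, it is an affine function of ${\rm Re}\,z$. So for some $a$, the function $u'-au$ is constant on $\iota(\Delta)$. It is also constant on the leaves, hence on an open set, hence everywhere.\hfill $\Box$

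\medskip

The group $\beta(H)$ is finitely generated and not discrete, so $H$ surjects onto $\Z^2$. By Lemma~\ref{affine}, there is a homomorphism $\rho$ from $L$ to the affine group of $\R$ such that $u\circ g=\rho(g)\circ u$. The functions $|du|$ and $|d(u\circ g)|$ have the same finite positive supremum, so $\rho(g)$ is an isometry. In particular $|du_s|=|du|$ for every $s\in L/H$.

Apply Lemma~\ref{sum} at a point $x_0$ where $du\neq0$. For each $R$, only finitely many cosets $gH\in L/H$ satisfy $|\rho(g)^{-1}(u(x_0))|\le R$. So $\rho(L)$ is discrete, and $H$ has finite index in $\ker\rho$. If $\rho(L)$ is finite, then (II) holds. We assume from now on that $\rho(L)$ is infinite.

We claim that $L$ has finite index in $\Gamma$. Otherwise $X_L$ is noncompact. Choose a smoothly bounded compact domain in $X_L$ containing the image of $\{0<\phi<1\}$, and let $E$ be an unbounded component of its complement. Let $E'$ be any component of the preimage of $E$ in $X_H$. Let $\widetilde E$ be a component of the preimage of $E'$ in $\Xt$, and $L_E$ its stabilizer in $L$.

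On $\widetilde E$ the function $\phi$ is constant, equal to $0$ or $1$. By (c), $u$ is bounded on one side there. So $\rho(L_E)$ contains no nontrivial translation, and has order at most $2$. It follows that $L_E\cap H$ has finite index in $L_E$, which means that $E'\to E$ is a finite covering. In particular, $E'$ is unbounded and has compact boundary. The covering $X_H\to X_L$ has infinite degree, so there are infinitely many such components $E'$. This is impossible, since $X_H$ has two ends. The claim is proved.

The group $\ker\rho$ is finitely generated, since $H$ is. Let $N$ be the intersection of its finitely many subgroups of index $[\ker\rho:H]$. Then $N$ is contained in $H$, has finite index in $\ker\rho$, and is normal in $L$. Choose $g\in L$ such that $\rho(g)$ is a nontrivial translation. The group $\Gamma_1=N\rtimes\langle g\rangle$ has finite index in $\Gamma$, and its projection onto $\Z$ has kernel $N=H\cap\Gamma_1$. By Lemma~\ref{affine}, $N$ leaves invariant every potential parallel to $u$. So (I) holds.\hfill $\Box$

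\medskip

{\it Proof of Theorem~\ref{B}.} Choose a marked cut $(H,\phi,u)$. Alternative (I) of Proposition~\ref{dichotomy} gives one of the first two cases of the theorem. Assume that (II) holds. We only have to count double cosets.

Let $Q\subset\Xt$ be a compact set such that $\{0<\phi<1\}\subset HQ$. If $g\notin L$, Proposition~\ref{cross} provides a point $x$ such that $\phi(x)$ and $\phi(gx)$ both lie in $(0,1)$. Then $gHQ$ meets $HQ$. So $g\in H\gamma H$ for one of the finitely many $\gamma$ with $\gamma Q\cap Q\neq\emptyset$. Since $L/H$ is finite, $H\backslash\Gamma/H$ is finite.\hfill $\Box$

\medskip

{\it Proof of Theorems~\ref{A} and~\ref{C}.} Fix a vertex $o$ of $C$, and a smooth compactly supported function $\lambda\ge0$ on $\Xt$ with $\sum_{g\in\Gamma}\lambda(g^{-1}x)=1$. For a half-space $\h$ with stabilizer $H_\h$, put
$$\phi_\h(x)=\sum_{g\in\Gamma,\ go\in\h}\lambda(g^{-1}x).$$
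Then $\phi_{g\h}=\phi_\h\circ g^{-1}$ and $\phi_{\h^*}=1-\phi_\h$.

Let $Q\subset\Xt$ be a compact set whose translates cover $\Xt$. Only finitely many terms $\lambda(g^{-1}x)$ are nonzero on $Q$, and only finitely many half-spaces separate $o$ from the corresponding vertices $go$. So for all but finitely many cosets $H_\h g$, the function $\phi_\h$ is constant on $gQ$, equal to $1$ if $o\in g^{-1}\h$ and to $0$ otherwise. It follows that $(H_\h,\phi_\h)$ is a cut whenever $\h$ is deep.

Choose a potential for one half-space in each deep orbit, and translate it. This gives potentials $u_\h$, for all deep $\h$, with $u_{g\h}=u_\h\circ g^{-1}$. We call two deep half-spaces parallel if their marked cuts are. The crucial observation is that
\begin{center}
{\it two deep half-spaces which are not parallel must cross.}
\end{center}
Indeed, by Proposition~\ref{cross}, there is a point where $\phi_\h+\phi_\kk>1$. This forces $go\in\h\cap\kk$ for some $g$. The other three intersections are treated in the same way, using the other corners of the square.

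Suppose that some deep half-space $\h$ satisfies (II). Its orbit is infinite, and only finitely many of its translates are parallel to it, so it crosses all the others. By the proof of Theorem~\ref{B}, its stabilizer is as in the third case of that theorem. This is the second alternative of Theorem~\ref{C}. Moreover, the orbit of $\h$ meets infinitely many parallelism classes, so it contains infinitely many pairwise crossing half-spaces. Hence this situation does not arise when $\dim C<\infty$.

We may now assume that every deep half-space satisfies (I). Each parallelism class then has a stabilizer of finite index. By Lemma~\ref{deep}, there are only finitely many classes $P_1,\ldots,P_k$. Representatives of these classes cross pairwise, so $k\le\dim C$.

If $C$ is finite dimensional and the action is essential, every half-space is deep, and it is parallel to its complement because they do not cross. So the $P_i$ partition the hyperplanes into families which cross one another. If in addition $C$ is irreducible, this forces $k\le1$.

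For each $i$, apply (I) to one element of $P_i$. We get a finite index subgroup $\Gamma_i$ and a standard homomorphism of $\Gamma_i$, whose kernel $N_i$ is finitely generated. If $\h\in P_i$, then $u_{\nu\h}=u_\h$ for all $\nu\in N_i$. By Lemma~\ref{sum}, only finitely many translates of $\h$ can have this same potential. So $N_i$ has finite orbits on $P_i$. By Lemma~\ref{deep}, only finitely many elements of $P_i$ separate two points of $N_io$.

Let $\Gamma_0$ be the intersection of the $\Gamma_i$ (or $\Gamma$, if $k=0$), and let $N$ be the intersection of $\Gamma_0$ with all the $N_i$. For $\nu\in N$, the number of deep half-spaces separating $o$ from $\nu o$ is bounded, by what we just proved. The number of non-deep ones is bounded by Lemma~\ref{deep}. So $N$ has a bounded orbit, and it fixes a point.

Finally, put $X_0=X_{\Gamma_0}$. For each $i$ there is a standard homomorphism $p_i$ of $\Gamma_0$ with kernel contained in $N_i$. For a homomorphism onto $\Z$, take the restriction. For a fibration $X_{\Gamma_i}\to\Sigma_i$, take the Stein factorization of $X_0\to\Sigma_i$. The common kernel of the $p_i$ lies in $N$, which concludes the proof.\hfill $\Box$

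\medskip

{\it Proof of Corollary~\ref{hom}.} Apply Theorem~\ref{A} to the action defined by $\varphi$. The standard homomorphisms with target $\Z$ or $\Z^2$ factor through the abelianization, and the others come from fibrations over surfaces of genus at least $2$. The stabilizer in $G$ of any point preserves a cube, so it is finite. If $G$ is virtually torsion-free, we first replace $X$ by a finite cover on which $\varphi$ has torsion-free image.\hfill $\Box$

\medskip

{\it Proof of Corollary~\ref{hyp}.} K\"ahler groups have even first Betti number, so $\Gamma$ is not virtually cyclic. Apply Theorem~\ref{A} to a K\"ahler subgroup of finite index; we may take $\Gamma_0$ normal in $\Gamma$. Each $p_i$ has infinite kernel. Otherwise $\Gamma_0$ would be an extension of $\Z$, $\Z^2$ or a surface group by a finite group. It would then be virtually isomorphic to that group (see the end of the proof of Proposition~\ref{virtual}), which is excluded.

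In a non-elementary hyperbolic group, two infinite normal subgroups $N$ and $N'$ have infinite intersection. Indeed, take $a\in N$ of infinite order. If $N\cap N'$ were finite, each element of $N'$ would commute with a nontrivial power of $a$. Then $N'$ would be virtually cyclic, which is impossible for an infinite normal subgroup.

So the common kernel of the $p_i$ is infinite, and so is the intersection of its finitely many conjugates in $\Gamma$. This intersection is normal in $\Gamma$ and fixes a point.\hfill $\Box$

\medskip

{\it Proof of Corollary~\ref{fix}.} If all finite index subgroups of $\Gamma$ have finite abelianization, none of them has a standard homomorphism. So $k=0$ in Theorem~\ref{A}. Then $\Gamma_0$ fixes a point, $\Gamma$ has a bounded orbit, and $\Gamma$ fixes a point. Conversely, a surjection onto $\Z$ from a subgroup of index $m$ induces an action of $\Gamma$ on the standard cubulation of $\R^m$ with unbounded orbits.\hfill $\Box$

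\begin{rem}
{\rm A subgroup with finitely many double cosets is contained in only finitely many subgroups. So if it has infinite index, it is not separable. By Theorem~\ref{C}, the first conclusion of Theorem~\ref{A} therefore holds in arbitrary dimension, for some finite $k$, provided that each half-space stabilizer is separable, or is infinitely generated, or has first Betti number at most $1$. If the third case of Theorem~\ref{B} never occurs, then this conclusion and the three corollaries hold for all $\cat$ cubical complexes. We leave this question open.}
\end{rem}


\end{document}
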